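\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,xspace,hyperref}

\title[Higher rank lattices and totally disconnected groups]{Commensurated subgroups and actions of higher rank lattices on totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

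\begin{document}

\begin{abstract}
We prove that whenever an irreducible lattice in a higher rank semisimple Lie group acts by automorphisms on a totally disconnected locally compact group, it preserves a compact open subgroup. Thus all these lattices have the outer commensurator-normalizer property of Shalom and Willis, including the cocompact ones and those without property (T).

Over a non-archimedean field this statement is false. For lattices in split simple groups of higher rank, in characteristic different from two, we show that an invariant compact open subgroup exists as soon as a single element of infinite order has one. We deduce the Margulis--Zimmer conjecture for $S$-arithmetic groups over function fields of odd characteristic, isotropic or not, when the group has absolute rank at least two and splits at the places of $S$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
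\tableofcontents

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is \textbf{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$. These are exactly the preimages of compact open subgroups under homomorphisms from $\Gamma$ to totally disconnected locally compact (\tdlc) groups. A. Le Boudec and P. Wesolek \cite{LBW} showed that Neretin's groups have three commensurability classes of closed commensurated subgroups, and that Thompson's group $T$ has two. The prototype for such results is a conjecture of G. Margulis and R. Zimmer from the late 1970s. It predicts that a higher rank $S$-arithmetic group has no commensurated subgroups other than the obvious ones; see \cite{SW}.

We approach this conjecture through a more general question: how can a higher rank lattice act on a \tdlc group? All actions on \tdlc groups below are by topological automorphisms.

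\subsection{Elliptic actions}

\begin{defn}
An automorphism, or a group of automorphisms, of a \tdlc group $H$ is \textbf{elliptic} if it preserves some compact open subgroup of $H$.
\end{defn}

Our first result is a fixed point theorem with no hypothesis on $H$ or on the action.

\begin{thm}[See Theorem \ref{thm:real}]\label{intro:real}
Let $G$ be a connected semisimple Lie group with trivial center, no compact factors, and real rank at least two. Let $\Gamma\leq G$ be an irreducible lattice. Then every action of $\Gamma$ on a \tdlc group is elliptic.
\end{thm}

If $G$ is defined over a non-archimedean field, then $G$ is itself a \tdlc group, and the conjugation action of $\Gamma$ on $G$ is not elliptic. In that action no element of infinite order is elliptic. The second result says that every non-elliptic action has this feature.

\begin{thm}[See Theorem \ref{thm:nonarch}]\label{intro:nonarch}
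Let $k$ be a non-archimedean local field of characteristic different from $2$. Let $\bG$ be a split, simply connected, almost simple $k$-group of rank at least two, and let $\Gamma\leq\bG(k)$ be a lattice. For an action of $\Gamma$ on a \tdlc group, the following are equivalent:
\begin{enumerate}[(1)]
\item $\Gamma$ is elliptic;
\item some element of $\Gamma$ of infinite order is elliptic.
\end{enumerate}
\end{thm}

\subsection{Commensurated subgroups}

Following Y. Shalom and G. Willis \cite{SW}, a group $\Gamma$ has the \textbf{outer commensurator-normalizer property} if the following holds. For every homomorphism $\psi:\Gamma\to\Delta$ and every subgroup $\Lambda\leq\Delta$ commensurated by $\psi(\Gamma)$, some subgroup commensurable with $\Lambda$ is normalized by $\psi(\Gamma)$.

\begin{thm}[See Section \ref{sec:comm}]\label{intro:outer}
Every lattice $\Gamma$ as in Theorem \ref{intro:real} has the outer commensurator-normalizer property. In particular, every commensurated subgroup of $\Gamma$ is finite or of finite index.
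\end{thm}

The second assertion is the Margulis--Zimmer conjecture for $\Gamma$. It was proved by T. N. Venkataramana \cite{Ven} in $\mathbb{Q}$-rank at least two, and recently by Shalom, Venkataramana and Willis \cite{SVW} for all non-uniform lattices. The outer property was introduced in \cite{SW} and proved there for arithmetic Chevalley groups, using bounded generation. All these arguments rest on unipotent elements. Cocompact lattices have none, and they are not boundedly generated \cite{CRRZ}. For cocompact lattices the conjecture was known to follow from the Greenberg--Shalom hypothesis \cite{BFMvL}, which is open. Theorem \ref{intro:outer} covers, for instance, the cocompact lattices of $\SL_3(\Rb)$ and the irreducible cocompact lattices of $\mathrm{PSL}_2(\Rb)\times\mathrm{PSL}_2(\Rb)$.

Infinite linear groups in positive characteristic never have the outer property \cite{SW}. Theorem \ref{intro:nonarch} is a substitute for it, and a version for products gives the following.

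\begin{thm}[See Theorem \ref{thm:ff}]\label{intro:ff}
Let $\Kb$ be a global function field of odd characteristic. Let $\bG$ be a simply connected, absolutely almost simple $\Kb$-group of absolute rank at least two, and let $S$ be a finite non-empty set of places at which $\bG$ splits. Then every commensurated subgroup of an $S$-arithmetic subgroup of $\bG(\Kb)$ is either finite or $S'$-arithmetic for some non-empty $S'\subseteq S$.
\end{thm}

This is proved in \cite{SVW} when $\bG$ is a Chevalley group and $|S|=1$. Here $\bG$ may be anisotropic over $\Kb$. If $\bG$ is an inner form, the hypothesis on $S$ excludes only finitely many places. The splitting assumption is used in an essential way in our proof. We do not treat non-split places, nor products of rank one groups over non-archimedean fields.

\subsection{Applications}

\begin{cor}\label{intro:graph}
Let $\Gamma$ be as in Theorem \ref{intro:real} or Theorem \ref{intro:nonarch}. A homomorphism from $\Gamma$ to a \tdlc group either has relatively compact image, or has finite kernel and discrete image. Every action of $\Gamma$ on a connected locally finite graph is proper or has finite orbits.
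\end{cor}

The next statement is a case of the Greenberg--Shalom hypothesis. It uses the outer property, because $\Lambda$ is not assumed to lie in a lattice.

\begin{cor}\label{intro:GS}
Let $G$ and $\Gamma$ be as in Theorem \ref{intro:real}. A discrete Zariski dense subgroup $\Lambda\leq G$ that is commensurated by $\Gamma$ is commensurable with $\Gamma$.
\end{cor}

\subsection{The method}

Fix a compact open subgroup $U\leq H$. We study the growth of the index $[U:U\cap\gamma U]$ as $\gamma$ follows a typical geodesic. In Section \ref{sec:stable} we show that its exponential rate is the mean of the modular cocycle of a random closed subgroup of $H$. This is a random version of the theorem of U. Baumgartner and G. Willis \cite{BW} that computes the scale of an automorphism on the closure of its contraction group. In higher rank the cocycle is cohomologous to a character. It also takes rational values, so the character is trivial when $G$ is connected.

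Passing from subexponential growth to a fixed point is easy with property (T). This two-step scheme is familiar from the Zimmer program \cite{BFH}. Without property (T) we use the spectral gaps of the factors of $G$ on $L^2(\Gamma\backslash G)$. The gap of one factor beats a small exponential loss controlled by the other, in the spirit of V. Lafforgue's work \cite{Laf}. For other uses of the interplay between factors in place of property (T), see \cite{Sha,BGL,MY}.

Over non-archimedean fields the character may be non-trivial. There we use that the root subgroups $\SL_2$ spread small subsets of $\Gamma\backslash G$ at the optimal rate, as in \cite{GGN}. This rate turns out to be exactly sufficient.

\section{Preliminaries}

The letter $C$ denotes a positive constant that may change from line to line.

\subsection{Compact open subgroups}

Let $H$ be a \tdlc group. For compact open subgroups $V,W$, set
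\[
\iota(V,W):=\log[V:V\cap W].
\]
The function $\iota$ satisfies the triangle inequality, and $\iota(V,W)=\iota(W,V)$ if $V$ and $W$ have the same Haar measure. For a closed subgroup $L\leq H$ with left Haar measure $\vol_L$, put
\[
[V:W]_L:=\frac{\vol_L(L\cap V)}{\vol_L(L\cap W)}=\frac{[L\cap V:L\cap V\cap W]}{[L\cap W:L\cap V\cap W]}\in\mathbb{Q}_{>0}.
\]
This number depends only on which cosets of $V\cap W$ in $V\cup W$ meet $L$. It is therefore a continuous function of $L$ on the Chabauty space $\Sub(H)$. Writing $v_p$ for the $p$-adic valuation, we have
\begin{equation}\label{eq:rel}
\begin{gathered}
-\iota(W,V)\leq\log[V:W]_L\leq\iota(V,W),\\
\textstyle\sum_p|v_p([V:W]_L)|\log p\leq\iota(V,W)+\iota(W,V).
\end{gathered}
\end{equation}

By Willis' theory of the scale and R. M\"oller's formula for it \cite{Wil,Mol}, an automorphism $\gamma$ is elliptic if and only if $\iota(V,\gamma^nV)=o(|n|)$ as $n\to\pm\infty$. A group with an elliptic subgroup of finite index is elliptic, as one sees by intersecting finitely many translates.

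\begin{lem}\label{lem:L2}
Let $\Delta$ be a group of automorphisms of $H$ preserving the Haar measure. If $\Delta$ fixes a non-zero vector $w\in L^2(H)$, then $\Delta$ is elliptic.
\end{lem}

\begin{proof}
Let $\Omega$ be the set of $h\in H$ with $|\ip{w(h^{-1}\,\cdot)}{w}|>\|w\|^2/2$. It is a relatively compact, $\Delta$-invariant neighborhood of $1$. Choose a compact open subgroup $V\subseteq\Omega$. For $\gamma\in\Delta$, the index $[\gamma V:\gamma V\cap V]$ is at most the number of cosets of $V$ meeting $\Omega$. By the theorem of Schlichting and Bergman--Lenstra \cite{Sch,BL}, $\Delta$ preserves a subgroup commensurable with $V$. The closure of this subgroup is compact and open.
\end{proof}

Suppose a countable group $\Gamma$ acts on $H$, and fix a compact open subgroup $U$. Replace $H$ by the open subgroup $H_1$ generated by the $\gamma U$, and divide by the kernel of the action of $H_1$ on $\bigsqcup_\gamma H_1/\gamma U$. This kernel is a compact invariant normal subgroup contained in $U$, and the quotient is second countable. An invariant compact open subgroup of the quotient lifts to one of $H$. \emph{We may and do assume that $H$ is second countable.} It then has countably many compact open subgroups, and $\Sub(H)$ is compact and metrizable.

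\subsection{Lattices}\label{ss:lattices}

Until the end of Section \ref{sec:nonarch}, $G=G_1\times\dots\times G_d$, where $G_i$ is the group of $k_i$-points of a simply connected, almost simple, isotropic group over a local field $k_i$. The $k_i$ are either all archimedean or all non-archimedean, and the sum of the ranks is at least two. We fix an irreducible lattice $\Gamma\leq G$ and put $X:=\Gamma\backslash G$, with invariant probability measure $m$. We write $R(g)f(x):=f(xg)$, and $L^2_0(X)$ denotes the space of functions of mean zero.

Let $|g|$ be the word length for a compact generating set of $G$, and let $h(x):=\min_{\gamma\in\Gamma}|\gamma x|$. In the non-archimedean case we fix a compact open subgroup $K=K_1\times\dots\times K_d$ and take $|\cdot|$ to be $K$-bi-invariant. We then write $K(r)\trianglelefteq K$ for the congruence subgroup of level $r$. We use the following results.

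\begin{enumerate}[(F1)]
\item The group $\Gamma$ is finitely generated, and its normal subgroups are central or of finite index \cite{Mar}. In particular, it has finite abelianization.
\item The word length of $\gamma\in\Gamma$ is at most $C(1+|\gamma|)$ \cite{LMR}, and $h\in L^2(X)$; see \cite[\S2]{Sha} or \cite[\S5]{dlS}.
\item Matrix coefficients of unitary representations of $G_i$ without invariant vectors vanish at infinity \cite{HM}. By irreducibility, this applies to $L^2_0(X)$.
\item In the archimedean case, some tensor power of $L^2_0(X)$ is tempered for $G_i$. This is the strong spectral gap \cite{Clo,KS}, combined with \cite{Cow}. Consequently \cite{Nev}, let $\mu$ be a symmetric probability measure on $G_i$ whose support generates a subgroup with non-amenable closure. Then $\mu$ acts with norm less than $1$ on $L^2_0(X)$ and on $L^2_0(X)\otimes L^2_0(X)$.
\item Suppose $k_1$ is non-archimedean of characteristic not $2$, and $G_1$ is split of rank at least two. Let $Z\cong\SL_2(k_1)$ be the subgroup attached to a root. Every unitary representation of $G_1$ without invariant vectors is tempered for $Z$ \cite[\S4]{Oh}.
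\end{enumerate}

\subsection{The drift}\label{ss:drift}

Let $\Gamma$ act on $H$, and fix a compact open subgroup $U\leq H$. By (F1), $\Gamma$ preserves the Haar measure of $H$, which we normalize so that $U$ has measure $1$.

Choose a Borel fundamental domain $D$ for $\Gamma$ in $G$ such that $|x|\leq h(x)+1$ on $D$. Put
\[
\bU(x):=\gamma U\quad\text{for }x\in\gamma D,\qquad\delta(x,g):=\iota(\bU(x),\bU(xg)).
\]
Then $\delta(\cdot,g)$ is a function on $X$, and (F2) gives
\begin{equation}\label{eq:int}
\delta(x,g)\leq C\big(1+|g|+h(x)+h(xg)\big).
\end{equation}

In the non-archimedean case we choose $D$ so that moreover
\begin{equation}\label{eq:lc}
\bU(xk)=\bU(x)\quad\text{whenever }k\in K(r)\text{ and }r\geq C(1+h(x)).
\end{equation}
To do so, let $g$ be a shortest representative of a double coset in $\Gamma\backslash G/K$. As $\Gamma$ is discrete, the finite group $g^{-1}\Gamma g\cap K$ meets $K(r)$ trivially for some $r\leq C(1+|g|)$. It therefore has a fundamental domain $D_g$ in $K$ which is a union of cosets of $K(r)$. Let $D$ be the union of the sets $gD_g$.

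\begin{defn}
Put $F(g):=\int_X\delta(x,g)\,dm(x)$. The \textbf{drift} of $a\in G$ is $\lambda(a):=\lim_nF(a^n)/n$.
\end{defn}

The function $F$ is symmetric, subadditive, and at most $C(1+|g|)$. Changing $U$ changes $F$ by a bounded amount.

Let $\pi$ be the representation of $\Gamma$ on $L^2(H)$. The induced representation $\Lc$ consists of the maps $f:G\to L^2(H)$ with $f(\gamma x)=\pi(\gamma)f(x)$ whose pointwise norm $|f|$ lies in $L^2(X)$. The group $G$ acts on it by $R$. It contains the unit vector $u(x):=\mathbf{1}_{\bU(x)}$.

\begin{lem}\label{lem:slow}
Let $G'$ be a product of some of the $G_i$, and suppose $F(g)=o(|g|)$ on $G'$. For every compactly supported probability measure $\mu$ on $G'$, we have $\ip{R(\mu)^nu}{u}\geq e^{-o(n)}$. If $G'$ has property (T), then $\Lc$ has a non-zero $G'$-invariant vector.
\end{lem}

\begin{proof}
We have $\ip{R(g)u}{u}=\int e^{-\delta(x,g)}\,dm(x)$, so the first claim follows from Jensen's inequality. If $G'$ has property (T) and $\Lc$ has no $G'$-invariant vector, then $\|R(\mu)\|<1$ for a suitable $\mu$. This contradicts the first claim.
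\end{proof}

\section{Stable subgroups and their modular cocycle}\label{sec:stable}

Fix $a\in G$. An \textbf{integrable field} is a $\Gamma$-equivariant Borel map $\bV$ from $G$ to the compact open subgroups of $H$ such that $\iota(\bU,\bV)$ and $\iota(\bV,\bU)$ are integrable on $X$. Right translates and finite intersections of integrable fields are integrable. The \textbf{stable subgroup} of $\bV$ at $x$ is
\[
L_{\bV}(x):=\overline{\bigcup_{n\geq0}\ \bigcap_{j\geq n}\bV(xa^j)}.
\]
The map $L_{\bV}:G\to\Sub(H)$ is Borel and $\Gamma$-equivariant, and $L_{\bV}(xa)=L_{\bV}(x)$.

The following computation is the heart of the paper. Its two steps correspond to the two conditions in Willis' definition of a tidy subgroup \cite{Wil}.

\begin{prop}\label{prop:pesin}
For every integrable field $\bV$,
\[
\int_X\log[\bU(xa):\bU(x)]_{L_{\bV}(x)}\,dm(x)=\lambda(a).
\]
\end{prop}

\begin{proof}
Write $L:=L_{\bV}(x)$ and $V_n:=\bV(xa^n)$, and let $\mathbb{E}$ denote integration over $X$. Set $V_{[i,j]}:=V_i\cap\dots\cap V_j$ and $V_n^+:=\bigcap_{j\geq n}V_j$. The compact groups $V_n^+$ increase with $n$, and their union is dense in $L$.

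Replacing $\bU$ by $\bV$ changes the integrand by the coboundary of an integrable function. It also changes $F(a^n)$ by a bounded amount. So we must show that $\beta:=\mathbb{E}\log[V_1:V_0]_L$ equals $\lambda(a)=\lim\frac1n\mathbb{E}\,\iota(V_n,V_0)$. Since $n\beta=\mathbb{E}\log[V_n:V_0]_L$, the inequality $\beta\leq\lambda(a)$ follows from \eqref{eq:rel}.

\medskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{eq:step1}
\mathbb{E}\log[V_n^+:V_n^+\cap V_0]\geq n\lambda(a)-o(n).
\end{equation}
The index $[V_{[1,j]}:V_{[0,j]}]$ is the size of the orbit of the coset $V_0$ under $V_{[1,j]}$. By compactness, it decreases to $[V_1^+:V_0^+]$ as $j\to\infty$. Put $\eta:=\mathbb{E}\log[V_1^+:V_0^+]$. By stationarity and dominated convergence,
\[
\mathbb{E}\log[V_n^+:V_0^+]=n\eta,\qquad\mathbb{E}\log[V_n:V_{[0,n]}]=n\eta+o(n).
\]
We have $V_0^+=(V_n^+\cap V_0)\cap V_{[0,n]}$, and so $[V_n^+\cap V_0:V_0^+]\leq[V_n\cap V_0:V_{[0,n]}]$. Therefore
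\[
[V_n^+:V_n^+\cap V_0]\geq\frac{[V_n^+:V_0^+]}{[V_n\cap V_0:V_{[0,n]}]}=\frac{[V_n^+:V_0^+]}{[V_n:V_{[0,n]}]}\,[V_n:V_n\cap V_0].
\]
Taking logarithms and integrating gives \eqref{eq:step1}.

\medskip\noindent\emph{Step 2.} Put $W_i:=L\cap V_i$. The compact group $W_i$ is covered by finitely many left cosets of $W_{i+1}$, each of which meets the dense subgroup $\bigcup_nV_n^+$. Hence there is a least integer $M_i\geq0$ with $W_i\subseteq V^+_{i+M_i}W_{i+1}$. The sequence $(M_i)$ is stationary.

Fix $M$ and $n$, put $Q:=V^+_{n+M}$, and let $0\leq i<n$. If $M_i\leq M$, then $QW_i\subseteq QW_{i+1}$. In any case, $QW_i$ is covered by at most $[V_i:V_i\cap V_{i+1}]$ right translates of $QW_{i+1}$ by elements of $W_i$. These translations preserve $\vol_L$, because $W_i$ is compact. Hence
\[
\log\vol_L(QW_0)\leq\log\vol_L(QW_n)+\sum_{i=0}^{n-1}\mathbf{1}_{M_i>M}\,\iota(V_i,V_{i+1}).
\]
Counting left cosets gives
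\begin{align*}
\vol_L(QW_0)&\geq[V_n^+:V_n^+\cap V_0]\,\vol_L(W_0),\\
\vol_L(QW_n)&\leq[V^+_{n+M}:V_n^+]\,\vol_L(W_n).
\end{align*}
Combining these inequalities with \eqref{eq:step1} and integrating, we obtain
\[
n\beta\geq n\lambda(a)-o(n)-M\eta-n\,\mathbb{E}\big(\mathbf{1}_{M_0>M}\,\iota(V_0,V_1)\big).
\]
Divide by $n$ and let $n\to\infty$, then let $M\to\infty$. We get $\beta\geq\lambda(a)$.
\end{proof}

In the non-archimedean case, we say that $g\in G$ is \textbf{contracted} by $a$ if $a^{-j}ga^j\to1$ as $j\to+\infty$. The convergence is then exponentially fast. Let $P_a$ be the closed subgroup generated by the centralizer of $a$ and, in the non-archimedean case, by the elements contracted by $a$.

\begin{prop}\label{prop:L}
There is a $\Gamma$-equivariant Borel map $L:G\to\Sub(H)$ such that, for every $g\in P_a$, we have $L(xg)=L(x)$ for almost all $x$, and such that
\[
b(x,g):=\log[\bU(xg):\bU(x)]_{L(x)}
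\]
satisfies $\int_Xb(x,a)\,dm(x)=\lambda(a)$. The function $b$ is a cocycle for the action of $P_a$ on $X$, and $|b|\leq\delta$.
\end{prop}

\begin{proof}
Let $C_0$ be a countable dense subgroup of the centralizer of $a$, exhausted by an increasing sequence of finite sets $S_j$. Put $\bV_j(x):=\bigcap_{c\in S_j}\bU(xc)$ and $L:=\bigcap_jL_{\bV_j}$. The decreasing sequence $L_{\bV_j}(x)$ converges to $L(x)$ in $\Sub(H)$. So the formula for the integral follows from Proposition \ref{prop:pesin}, \eqref{eq:rel} and dominated convergence.

Let $c\in C_0$. Since $c$ commutes with $a$, we have $L_{\bV_j}(xc)\supseteq L_{\bV_{j'}}(x)$ whenever $cS_j\subseteq S_{j'}$. Thus $L(xc)\supseteq L(x)$, and equality follows by using $c^{-1}$.

Now let $g$ be contracted by $a$. For $c\in C_0$ and almost every $x$, we have $h(xa^nc)=o(n)$. By \eqref{eq:lc}, $\bU(xga^nc)=\bU(xa^nc)$ for all large $n$. Hence $L(xg)=L(x)$.

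Translation acts continuously for convergence in measure, so the stabilizer of the class of $L$ is closed, and it contains $P_a$. The cocycle identity follows from this invariance, and the bound on $b$ from \eqref{eq:rel}.
\end{proof}

The next lemma is a standard commutation argument; compare \cite{Sha}.

\begin{lem}\label{lem:cob}
Suppose that $a$ acts ergodically on $X$. Suppose also that its centralizer carries a compactly supported probability measure $\mu$ with $\|R(\mu)\|<1$ on $L^2_0(X)$. Let $c:X\times P_a\to\Rb$ be a measurable cocycle with $c(\cdot,g)\in L^2(X)$ for all $g$, and put $\chi(g):=\int c(x,g)\,dm(x)$. Then $\chi$ is a continuous homomorphism, and there is $\varphi\in L^2(X)$ such that for all $g\in P_a$,
\[
c(x,g)=\chi(g)+\varphi(xg)-\varphi(x)\quad\text{almost everywhere.}
\]
\end{lem}

\begin{proof}
The map $g\mapsto c(\cdot,g)$ is a measurable cocycle in a separable Hilbert space, so it is continuous. Let $c_0(g)$ be the projection of $c(\cdot,g)$ to $L^2_0(X)$. For $z$ commuting with $a$, we have $(1-R(z))c_0(a)=(1-R(a))c_0(z)$. Integrating against $\mu$ gives $c_0(a)=(R(a)-1)\varphi$, where
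\[
\varphi:=-(1-R(\mu))^{-1}\int c_0(z)\,d\mu(z).
\]
So the cocycle $c_1(g):=c_0(g)-(R(g)-1)\varphi$ vanishes at $a$, and therefore $c_1(a^{-j}ga^j)=R(a^{-j})c_1(g)$. If $g$ commutes with $a$, this gives $c_1(g)=0$ by ergodicity. If $g$ is contracted by $a$, it gives $c_1(g)=0$ by continuity.
\end{proof}

\section{Lattices in Lie groups}\label{sec:real}

In this section the fields $k_i$ are archimedean.

\subsection{The drift vanishes}

\begin{prop}\label{prop:zero}
We have $F(g)=o(|g|)$ as $g\to\infty$ in $G$.
\end{prop}

\begin{proof}
Let $(a_t)_{t\in\Rb}$ be the split one-parameter subgroup of some $G_i$ attached to a fundamental coweight, and put $a:=a_1$. As the rank of $G$ is at least two, the centralizer of $a$ contains a non-compact almost simple subgroup of some factor. By (F3) and (F4), Lemma \ref{lem:cob} applies to $a$.

Take $L$ from Proposition \ref{prop:L}. For a prime $p$, put
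\[
b_p(x,g):=v_p\big([\bU(xg):\bU(x)]_{L(x)}\big).
\]
This is an \emph{integer valued} cocycle, and it is square integrable by \eqref{eq:rel} and \eqref{eq:int}. By Lemma \ref{lem:cob}, there are $\chi_p\in\Rb$ and $\varphi_p\in L^2(X)$ with
\[
b_p(x,a_t)=t\chi_p+\varphi_p(xa_t)-\varphi_p(x).
\]
Thus $e^{2\pi i\varphi_p}$ is an eigenfunction of the flow $(a_t)$, with eigenvalues $e^{-2\pi it\chi_p}$. The flow is mixing, so $\chi_p=0$. By \eqref{eq:rel} and dominated convergence, $\lambda(a)=\sum_p\chi_p\log p=0$.

Hence $F(a_t)=o(t)$. By the Cartan decomposition, every $g\in G$ is a product of two elements of a compact set and of one element $a_t$, with $0\leq t\leq C(1+|g|)$, for each fundamental coweight. The proposition follows by subadditivity.
\end{proof}

\subsection{Representations close to the trivial one}

In this subsection and the next we assume $d\geq2$, and we rename $G_2\times\dots\times G_d$ as $G_2$. On each simple factor, take the convolution square of a symmetric probability measure with a continuous, compactly supported density. Let $\mu_1$ and $\mu_2$ be the resulting product measures on $G_1$ and $G_2$. We write $\mu_i^n$ for convolution powers.

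By (F4), there is $r\in(e^{-1},1)$ such that $\mu_1$ and $\mu_2$ act with norm at most $r$ on $L^2_0(X)$, and $\mu_1$ acts with norm at most $r$ on $L^2_0(X)\otimes L^2_0(X)$.

The operators $A_i:=R(\mu_i)$ on $\Lc$ are commuting positive contractions. For $s>0$, let $\Vc_i(s)$ be the spectral subspace of $A_i$ for the interval $[e^{-s},1]$. Note that $G_1$ preserves $\Vc_2(s)$ and $G_2$ preserves $\Vc_1(s)$. We first show that vectors of $\Vc_2(s)$ cannot concentrate on small subsets of $X$.

\begin{lem}\label{lem:small}
Put $\eta:=s/\log(1/r)$. For $f\in\Vc_2(s)$ and measurable $E\subseteq X$,
\[
\|\mathbf{1}_Ef\|^2\leq4e^{2s}\,m(E)^{1-\eta}\|f\|^2.
\]
\end{lem}

\begin{proof}
Assume $m(E)>0$, and let $n\geq0$ be least with $r^n\leq m(E)^{1/2}$. Write $f=A_2^nw$ with $\|w\|\leq e^{sn}\|f\|$. Pointwise we have $|f|\leq R(\mu_2)^n|w|$. Splitting $|w|$ into its mean and a function of mean zero gives
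\[
\|\mathbf{1}_Ef\|\leq(m(E)^{1/2}+r^n)\|w\|\leq2m(E)^{1/2}e^{sn}\|f\|.
\]
Finally, $e^{sn}\leq e^sm(E)^{-\eta/2}$.
\end{proof}

\begin{prop}\label{prop:const}
There is $s>0$ such that for all $f\in\Vc_2(s)$ and $f'\in\Vc_1(s)$, the function $x\mapsto\ip{f(x)}{f'(x)}$ is almost everywhere constant on $X$.
\end{prop}

\begin{proof}
We may assume $\|f\|=1$, and we take $s$ small enough that $\eta\leq1/2$. Let $\psi$ be a real Lipschitz function on $X$ with mean zero and $|\psi|\leq1$, which is constant outside a compact set. It suffices to show that $\ip{\psi f}{f'}=0$ for all such $\psi$.

Fix a large $n$. For $y\in X$, define
\[
f_y:=\int\psi(yg)\,R(g)f\,d\mu_1^n(g)\in\Vc_2(s).
\]
Then $\|f_y\|\leq1$. Expanding the square and using the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fy}
\begin{split}
\int_X\|f_y\|^2\,dm(y)&\leq\int|\ip{R(g)\psi}{\psi}|\,d\mu_1^{2n}(g)\\
&\leq\Big(\int\ip{R(g)\psi}{\psi}^2\,d\mu_1^{2n}(g)\Big)^{1/2}\leq r^n.
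\end{split}
\end{equation}

Elements in the support of $\mu_1^n$ move points of $X$ by at most $Cn$, and they are $e^{Cn}$-Lipschitz. Moreover, balls in $G$ grow at most exponentially. So there is a constant $B$, depending only on $\mu_1$, with the following property for all large $n$. There is a partition of $X$ into $M\leq e^{Bn}$ measurable sets $E_j$, with points $y_j\in E_j$, such that
\[
|\psi(xg)-\psi(y_jg)|\leq e^{-n}\quad\text{for }x\in E_j\text{ and }g\in\operatorname{supp}\mu_1^n.
\]
One of the parts consists of the points far from the set where $\psi$ is not constant.

On $E_j$, the vector $A_1^n(\psi f)$ differs pointwise from $f_{y_j}$ by at most $e^{-n}R(\mu_1)^n|f|$. By Lemma \ref{lem:small}, the bound $\|f_{y_j}\|\leq1$, and H\"older's inequality,
\begin{align*}
\|A_1^n(\psi f)\|^2&\leq2e^{-2n}+C\sum_jm(E_j)^{1-\eta}\|f_{y_j}\|^2\\
&\leq2e^{-2n}+CM^\eta\Big(\sum_jm(E_j)\|f_{y_j}\|^2\Big)^{1-\eta}.
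\end{align*}
We have $\|f_y-f_{y_j}\|\leq e^{-n}$ for $y\in E_j$, so the last sum is at most $4r^n$ by \eqref{eq:fy}.

Choose $s$ so small that also $e^{B\eta}\leq r^{-1/4}$ and $e^s<r^{-1/8}$. This choice does not depend on $\psi$, $f$ or $f'$. Then $\|A_1^n(\psi f)\|\leq Cr^{n/8}$. Writing $f'=A_1^nw$ with $\|w\|\leq e^{sn}\|f'\|$, we get
\[
|\ip{\psi f}{f'}|\leq Cr^{n/8}e^{sn}\|f'\|\longrightarrow0.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:ext}
There are a continuous unitary representation $(\sigma,\mathcal{H})$ of $G$ and a $\Gamma$-equivariant isometry $J:\mathcal{H}\to L^2(H)$ such that $J^*\mathbf{1}_U\neq0$.
\end{cor}

\begin{proof}
Take $s$ from Proposition \ref{prop:const}. By Proposition \ref{prop:zero} and Lemma \ref{lem:slow}, the projection $f$ of $u$ to the spectral subspace of $A_1A_2$ for $[e^{-s},1]$ is non-zero. It lies in $\Vc_1(s)\cap\Vc_2(s)$. It also lies in the range of $A_1A_2$, so it is represented by a continuous map $f:G\to L^2(H)$.

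Let $g_i\in G_i$. Proposition \ref{prop:const} applies to $R(g_1)f$ and $R(g_2^{-1})f$, and shows that $\ip{f(xg_1)}{f(xg_2^{-1})}$ does not depend on $x$. Hence
\[
\ip{f(g)}{f(g')}_{L^2(H)}=\ip{R(g)f}{R(g')f}_{\Lc}\quad\text{for all }g,g'\in G.
\]
Let $\mathcal{H}\subseteq\Lc$ be the cyclic subrepresentation generated by $f$. The assignment $R(g)f\mapsto f(g)$ extends to an isometry $J$ on $\mathcal{H}$. It is $\Gamma$-equivariant because $f(\gamma g)=\pi(\gamma)f(g)$. As $\ip{f}{u}\neq0$, there is $x\in D$ with $\ip{f(x)}{\mathbf{1}_U}\neq0$. So $J^*\mathbf{1}_U\neq0$.
\end{proof}

\subsection{An elliptic element}

\begin{lem}\label{lem:elliptic}
There is an elliptic element $\gamma\in\Gamma$ whose projection to each simple factor of $G$ generates an unbounded subgroup.
\end{lem}

\begin{proof}
Suppose first that $\Gamma$ is not cocompact, and argue as in \cite{SW}. The lattice contains a non-trivial unipotent element $\gamma$. By irreducibility, all its projections are non-trivial. By (F2), the word length of $\gamma^{\pm n}$ is $O(\log n)$, so $\gamma$ is elliptic.

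Now suppose that $X$ is compact, so that $\delta(x,g)\leq C(1+|g|)$. We show that $\delta(x,g)=o(|g|)$ \emph{uniformly} in $x$. Every element of $\Gamma$ is then elliptic, and we can take for $\gamma$ any $\Rb$-regular element \cite{Mos}. By subadditivity we may assume $g\in G_i$, where $\{i,j\}=\{1,2\}$.

Let $y=y_1y_2$ be random with law $\mu_1\times\mu_2$. For $z\in G_j$ we have $xyz=xy_jzy_i$, so $\delta(x,y_jz)\leq\delta(xy,z)+C$. The law of $xy$ has density at most $C$ on $X$. Proposition \ref{prop:zero} therefore gives
\begin{equation}\label{eq:walk}
\sup_{x\in X}\int\delta(x,z)\,d\mu_j^n(z)\leq C+C\int F\,d\mu_j^{n-1}=o(n).
\end{equation}

Fix a small compact neighborhood $O$ of $1$ in $G$. For $x\in X$, put $E:=x(O\cap gOg^{-1})$. Then $m(E)\geq e^{-C(1+|g|)}$. For $x'\in E$ and $z\in G_j$, using that $g$ and $z$ commute,
\[
\delta(x,g)\leq C+\delta(x',g)\leq C+\delta(x',z)+\delta(x'z,g)+\delta(x'g,z).
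\]
Average over $x'\in E$, and over $z$ with respect to $\mu_j^n$. By \eqref{eq:walk} and the spectral gap of $\mu_j$,
\[
\delta(x,g)\leq C+o(n)+F(g)+r^nm(E)^{-1/2}\|\delta(\cdot,g)\|_2.
\]
Taking for $n$ a large fixed multiple of $|g|$ makes the last term bounded, and the right-hand side is then $o(|g|)$.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm:real}
Let $G$ and $\Gamma$ be as in Subsection \ref{ss:lattices}, with archimedean fields. Then every action of $\Gamma$ on a \tdlc group $H$ is elliptic.
\end{thm}

\begin{proof}
By Lemma \ref{lem:L2}, it suffices to find a non-zero $\Gamma$-invariant vector in $L^2(H)$.

If $d=1$, then $G$ has property (T). Proposition \ref{prop:zero} and Lemma \ref{lem:slow} give a non-zero $G$-invariant vector in $\Lc$. It is a constant map, and its value is $\Gamma$-invariant.

If $d\geq2$, take $\gamma$ from Lemma \ref{lem:elliptic}. We may choose $U$ to be preserved by $\gamma$. The non-zero vector $\xi:=J^*\mathbf{1}_U$ of Corollary \ref{cor:ext} is then fixed by $\sigma(\gamma)$. Since $\gamma$ is unbounded in every simple factor, (F3) implies that $\xi$ is fixed by $G$. Thus $J\xi$ is a non-zero $\Gamma$-invariant vector.
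\end{proof}

Theorem \ref{intro:real} follows by lifting the lattice to the group of real points of the simply connected algebraic cover.

\section{Lattices over non-archimedean fields}\label{sec:nonarch}

In this section the fields $k_i$ are non-archimedean. We assume that $G_1$ is split of rank at least two, and that $k_1$ has characteristic different from $2$. We write $G=G_1\times G'$ and $K=K_1\times K'$, where $G'$ may be trivial and $K_1$ is the group of integral points of $G_1$.

\begin{thm}\label{thm:nonarch}
Let $\Gamma$ act on a \tdlc group $H$. Suppose there is an elliptic element $\gamma\in\Gamma$ whose projection to $G_1$ generates an unbounded subgroup. Then the subgroup $\Gamma\cap(G_1\times K')$ is elliptic.
\end{thm}

When $G'$ is trivial this is Theorem \ref{intro:nonarch}, since $\Gamma$ is discrete. We choose $U$ to be preserved by $\gamma$. The main point is to show that the drift vanishes on $G_1$.

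\subsection{The drift as a norm}

Let $\varpi$ be a uniformizer of $k_1$, and let $q$ be the order of the residue field. \emph{In this section logarithms are taken in base $q$.} Let $Y$ be the cocharacter lattice of the standard split torus of $G_1$. We identify $y\in Y$ with $y(\varpi^{-1})\in G_1$. Fix a system of simple roots, and let $2\rho$ be the sum of the positive roots.

The drift is subadditive and homogeneous on $Y$, and it is invariant under the Weyl group. It therefore extends to an invariant seminorm $\lambda$ on $Y\otimes\Rb$. As the Weyl group acts irreducibly, $\lambda$ is zero or a norm. \emph{Until Proposition \ref{prop:nazero} we assume that $\lambda$ is a norm.} Put
\[
\kappa:=\inf\Big\{\frac{\lambda(y+t\alpha^\vee)-\lambda(y)}{2t}\ :\ y\in Y\otimes\Rb\text{ dominant},\ \alpha\text{ simple},\ t>0\Big\}.
\]
Convexity and invariance under reflections give $\kappa\geq0$.

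\begin{lem}\label{lem:wall}
For every $\varepsilon>0$ there are a simple root $\alpha$ and $a\in Y$ with the following properties:
\begin{enumerate}[(1)]
\item $\ip{\alpha}{a}=0$, and $\ip{\beta}{a}>0$ for all simple $\beta\neq\alpha$;
\item $a+\alpha^\vee$ is dominant;
\item $\lambda(a+\alpha^\vee)\leq\lambda(a)+2\kappa+2\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $(y,\alpha,t)$ for which the quotient defining $\kappa$ is less than $\kappa+\varepsilon$. Replace $y$ by $y-\frac12\ip{\alpha}{y}\alpha^\vee$. This point is dominant and lies in the wall of $\alpha$. By convexity, the quotient has not increased. After a small perturbation within the wall, $y$ is rational and satisfies (1). Let $a:=ny\in Y$, with $n$ large and divisible. Then (2) holds, and (3) follows from convexity once $1/n\leq t$.
\end{proof}

Fix $\varepsilon$, $\alpha$ and $a$ as in the lemma. The group $P:=P_a$ is the product of $G'$ with the standard parabolic subgroup of $G_1$ whose Levi subgroup has roots $\pm\alpha$. Let $N^-$ be the opposite unipotent radical, and put $2\rho_P:=2\rho-\alpha$. Let $Z\cong\SL_2(k_1)$ be the subgroup attached to $\alpha$. It centralizes $a$, and it is tempered on $L^2_0(X)$ by (F5).

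We can thus apply Lemma \ref{lem:cob} to the cocycle of Proposition \ref{prop:L}. We get
\begin{equation}\label{eq:cob}
b(x,p)=\chi(p)+\varphi(xp)-\varphi(x)\qquad(p\in P).
\end{equation}
The homomorphism $\chi$ vanishes on compact subgroups, and on the perfect groups $Z$ and $G'$. We have $|\chi|\leq F$ on $P$. Viewed as a linear form on $Y\otimes\Rb$, it satisfies
\begin{equation}\label{eq:chi}
\chi\leq\lambda,\qquad\chi(a)=\lambda(a),\qquad\chi(\alpha^\vee)=0.
\end{equation}

\begin{lem}\label{lem:dom}
The linear form $\chi-2\kappa\rho_P$ is dominant.
\end{lem}

\begin{proof}
It vanishes on $\alpha^\vee$. Let $\beta\neq\alpha$ be simple, and put $c:=-\frac12\ip{\alpha}{\beta^\vee}\geq0$. For small $t>0$, the points $y:=a-t\beta^\vee-tc\alpha^\vee$ and $y+tc\alpha^\vee$ are dominant. Using \eqref{eq:chi}, and then the definition of $\kappa$ twice,
\[
t\chi(\beta^\vee)=\chi(a)-\chi(y)\geq\lambda(a)-\lambda(y)\geq2\kappa t(1+c)=t\kappa\ip{2\rho_P}{\beta^\vee}.\qedhere
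\]
\end{proof}

\subsection{A finite measure on the flag variety}

For $x\in G$, define
\[
\Phi(x):=\varphi(x)+\log[U:\bU(x)]_{L(x)}.
\]
From \eqref{eq:cob}, \eqref{eq:rel} and the equivariance of $L$, we get for almost all $x$
\begin{equation}\label{eq:Phi}
\Phi(xp)=\Phi(x)-\chi(p),\qquad|\Phi(\gamma'x)-\Phi(x)|\leq\iota(U,\gamma'U),
\end{equation}
where $p\in P$ and $\gamma'\in\Gamma$. After modifying $\Phi$ on a null set, the first identity holds everywhere \cite[Appendix B]{Zim}. The restriction of $\Phi$ to $K$ then descends to $K/(K\cap P)=G/P$.

\begin{prop}\label{prop:tail}
With $\theta:=\kappa+2\varepsilon$, we have $\int_Kq^{\Phi(k)/\theta}\,dk<\infty$.
\end{prop}

\begin{proof}
Let $p\in Y$ be the element $-(a+\alpha^\vee)$. For an integer $t\geq1$, put
\[
\delta_t(x):=C_0\big(1+h(xp^t)\big)+\sup_{k,k'\in K}\iota\big(\bU(xk),\bU(xp^tk')\big),
\]
with $C_0$ a large constant. This depends only on the cosets $xK$ and $xp^tK$. By \eqref{eq:int} and Kingman's theorem, $\delta_t/t\to\lambda(p)$ in $L^1(X)$. Call $x\in K$ \textbf{good} if
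\[
\delta_t(x)\leq t(\lambda(a)+2\kappa+3\varepsilon).
\]
By Lemma \ref{lem:wall}(3), the measure of the set of points of $K$ that are not good tends to $0$ as $t\to\infty$.

We need this on thin subsets of $K$ as well. By Lemma \ref{lem:wall}(2), we have $p^{-t}(K\cap N^-)p^t\subseteq K$. Hence goodness is invariant under right multiplication by $K\cap N^-$. The set $(K\cap P)(K\cap N^-)$ is open in $K$, and Haar measure on it is a product of Haar measures. It follows that, for all large $t$, at least half of \emph{every} coset $x(K\cap P)\subseteq K$ is good.

Let $\tilde\varphi(x)$ be the average of $\varphi(xk)$ over $k\in K\cap Z$. By \eqref{eq:cob} and \eqref{eq:int}, we have $|\tilde\varphi-\varphi|\leq C_0(1+h)$ if $C_0$ was chosen large enough.

Now let $T$ be large, and put $E:=\{x\in K:\Phi(x)\geq T\}$. This is a union of cosets of $K\cap P$. The function $\Phi-\varphi$ is bounded on $K$, and $\chi(p^t)=-t\lambda(a)$. So \eqref{eq:cob} shows that almost every good $x\in E$ satisfies
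\[
\tilde\varphi(xp^t)\geq\varphi(x)-\delta_t(x)+t\lambda(a)\geq T-C-t(2\kappa+3\varepsilon).
\]
Let $E'\subseteq X$ be the set on which $\tilde\varphi\geq T-C-t(2\kappa+3\varepsilon)$, and let $\bar E$ be the image of $E$ in $X$. The map $K\to X$ has fibers of bounded size. Hence
\[
c\,m(\bar E)\leq\ip{R(p^t)\mathbf{1}_{E'}}{\mathbf{1}_{\bar E}}
\]
for a constant $c>0$ independent of $T$ and of large $t$.

Write $p^t=z^{-t}a^{-t}$, where $z\in Z$ corresponds to $\alpha^\vee$. The functions $R(a^{-t})\mathbf{1}_{E'}$ and $\mathbf{1}_{\bar E}$ are invariant under $K\cap Z$. The Harish-Chandra function of $Z$ at $z^{-t}$ is at most $C(1+t)q^{-t}$. Temperedness \cite{CHH} therefore gives
\[
c\,m(\bar E)\leq m(\bar E)m(E')+C(1+t)q^{-t}m(\bar E)^{1/2}.
\]
Choose a constant $C_1$ so large that $m(E')\leq c/2$ whenever $T-t(2\kappa+3\varepsilon)\geq C_1$. Take $t:=\lfloor(T-C_1)/(2\kappa+3\varepsilon)\rfloor$. Then $m(\bar E)\leq C(1+t)^2q^{-2t}$. Since $2/(2\kappa+3\varepsilon)>1/\theta$, this tail bound proves the proposition.
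\end{proof}

\subsection{Main theorem}

\begin{prop}\label{prop:nazero}
The seminorm $\lambda$ is zero.
\end{prop}

\begin{proof}
Suppose not, and carry out the construction above for a sequence $\varepsilon\to0$. Passing to a subsequence, we may assume that $\alpha$, and hence $P$, does not depend on $\varepsilon$. Let $\nu$ be the probability measure on $G/P$ proportional to $q^{\Phi/\theta}\,dk$, which exists by Proposition \ref{prop:tail}. Let $\omega:=\chi/\theta-2\rho_P$, viewed as a homomorphism $P\to\Rb$.

For $g\in G$ and $\xi=kP$ with $k\in K$, write $gk\in K\,p(g,\xi)$ with $p(g,\xi)\in P$. The Jacobian of $g$ at $\xi$ for the $K$-invariant measure is $q^{-2\rho_P(p(g,\xi))}$. By \eqref{eq:Phi}, for every $\gamma'\in\Gamma$ and Borel set $B\subseteq G/P$,
\begin{equation}\label{eq:conf}
\nu(\gamma'B)\geq q^{-\iota(U,\gamma'U)/\theta}\int_Bq^{\,\omega(p(\gamma',\xi))}\,d\nu(\xi).
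\end{equation}

\emph{A wandering set for $\gamma$.} By the Jordan decomposition, after replacing $\gamma$ by a power, its projection to $G_1$ has the form $g(ye)g^{-1}$. Here $y\in Y$ is dominant and non-zero, and $e$ commutes with $y$ and generates a relatively compact subgroup.

For $n^-\in N^-$, the sequence $y^jn^-y^{-j}$ converges to an element of the centralizer of $y$ in $N^-$, uniformly on compact sets. This centralizer is a proper closed subgroup of $N^-$, since $y$ pairs positively with the highest root. Let $B_0\subseteq N^-$ be a non-empty compact open set disjoint from it. After passing to a further power of $\gamma$, the element $e$ preserves $B_0P$, and $y^jB_0y^{-j}\cap B_0=\emptyset$ for all $j\geq1$.

Put $B:=gB_0P/P$. The sets $\gamma^jB$ are pairwise disjoint. As $y^jB_0y^{-j}$ stays bounded, we have
\[
\omega(p(\gamma^j,\xi))\geq j\omega(y)-C\|\omega\|\qquad(\xi\in B,\ j\geq0),
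\]
with $C$ independent of $\varepsilon$. Since $\gamma U=U$, the inequality \eqref{eq:conf} gives
\begin{equation}\label{eq:sum}
1\geq\sum_{j\geq0}\nu(\gamma^jB)\geq q^{-C\|\omega\|}\,\nu(B)\sum_{j\geq0}q^{j\omega(y)}.
\end{equation}
Note that $\nu(B)>0$, because $B$ is open and $\Phi$ is finite almost everywhere.

\emph{The case $\kappa=0$.} By Lemma \ref{lem:dom} and \eqref{eq:chi}, $\chi$ is dominant and has norm $1$ for the norm dual to $\lambda$. The root system is irreducible, so $\chi(y)$ is bounded below by a positive constant independent of $\varepsilon$. As $\theta=2\varepsilon$, we get $\omega(y)>0$ for small $\varepsilon$. This contradicts \eqref{eq:sum}.

\emph{The case $\kappa>0$.} Now $1/\theta$ and $\|\omega\|$ are bounded independently of $\varepsilon$. The action of $\Gamma$ on $G/P$ is minimal. Indeed, for $x\in X$ and large $r$, the sets $xK(r)a^{-j}$ equidistribute by (F3), and they are contained in $xPK(r)$. So every $P$-orbit in $X$ is dense.

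Thus finitely many $\Gamma$-translates of $B$ cover $G/P$. By \eqref{eq:conf}, $\nu(B)$ is bounded below independently of $\varepsilon$. On the other hand, Lemma \ref{lem:dom} gives
\[
\omega(y)\geq-(1-\kappa/\theta)\ip{2\rho_P}{y},
\]
and the right-hand side tends to $0$ with $\varepsilon$. So the last sum in \eqref{eq:sum} tends to infinity, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonarch}]
By Proposition \ref{prop:nazero}, the Cartan decomposition and subadditivity, $F(g)=o(|g|)$ on $G_1$. The group $G_1$ has property (T), so Lemma \ref{lem:slow} gives a non-zero $G_1$-invariant $f\in\Lc$. After averaging over a small compact open subgroup $K''\leq G'$, we may assume that $f$ is also $K''$-invariant. Choose $x\in G'$ with $f(x)\neq0$. The vector $f(x)\in L^2(H)$ is fixed by $\Gamma\cap(G_1\times xK''x^{-1})$, so this group is elliptic by Lemma \ref{lem:L2}. It is commensurable with $\Gamma\cap(G_1\times K')$, which is therefore elliptic too.
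\end{proof}

\section{Commensurated subgroups}\label{sec:comm}

Let $\Lambda$ be a commensurated subgroup of a group $\Delta$. The closure $H$ of the image of $\Delta$ in $\operatorname{Sym}(\Delta/\Lambda)$ is a \tdlc group, called the \textbf{Schlichting completion}; see \cite[\S3]{SW}. The closure of the image of $\Lambda$ is a compact open subgroup. The preimage in $\Delta$ of any compact open subgroup of $H$ is commensurable with $\Lambda$.

\begin{proof}[Proof of Theorem \ref{intro:outer}]
Suppose $\psi(\Gamma)$ commensurates $\Lambda\leq\Delta$. Replace $\Delta$ by the commensurator of $\Lambda$, and let $\Gamma$ act by conjugation on the Schlichting completion. By Theorem \ref{intro:real}, it preserves a compact open subgroup. The preimage of this subgroup is commensurable with $\Lambda$ and normalized by $\psi(\Gamma)$. The second assertion follows by taking $\Delta=\Gamma$ and applying the normal subgroup theorem.
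\end{proof}

\begin{lem}\label{lem:inforder}
Let $\Gamma$ be as in Subsection \ref{ss:lattices}. An infinite commensurated subgroup $\Lambda\leq\Gamma$ is Zariski dense in each factor and contains an element of infinite order.
\end{lem}

\begin{proof}
By irreducibility, the projection of $\Gamma$ to each factor has finite kernel. The identity component of the Zariski closure of the projection of $\Lambda$ is non-trivial and normalized by $\Gamma$. By Borel density, it is the whole factor.

The local field $k_1$ has only finitely many roots of unity of any given degree over it. So if $\Lambda$ were torsion, it would have finitely many traces in a non-trivial absolutely irreducible representation of $G_1$. By Burnside's theorem its image there would be finite, contradicting Zariski density.
\end{proof}

\begin{thm}\label{thm:ff}
Let $\Kb$, $\bG$ and $S$ be as in Theorem \ref{intro:ff}, and let $\Gamma\leq\bG(\Kb)$ be $S$-arithmetic. Every infinite commensurated subgroup $\Lambda\leq\Gamma$ is $S'$-arithmetic for some non-empty $S'\subseteq S$.
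\end{thm}

\begin{proof}
The group $\Gamma$ is an irreducible lattice in $G=\prod_{v\in S}G_v$, where $G_v:=\bG(\Kb_v)$. By Lemma \ref{lem:inforder}, $\Lambda$ contains an element $\gamma$ of infinite order. As $\Gamma$ is discrete, $\gamma$ generates an unbounded subgroup of some $G_v$. Write $G=G_v\times G'$, and put $\Gamma_v:=\Gamma\cap(G_v\times K')$. This is a $\{v\}$-arithmetic group, and it is commensurated by $\Gamma$.

The element $\gamma$ is elliptic on the Schlichting completion of $(\Gamma,\Lambda)$, since it normalizes the closure of $\Lambda$. By Theorem \ref{thm:nonarch}, $\Gamma_v$ normalizes a subgroup $\Lambda'\leq\Gamma$ commensurable with $\Lambda$.

We claim that $\Lambda'\cap\Gamma_v$ is infinite. Take a non-central $g\in\Lambda'$. For $\gamma'$ in a finite index subgroup of $\Gamma_v$, the commutator $[g,\gamma']$ lies in $\Lambda'\cap\Gamma_v$. If this intersection were finite, $g$ would centralize a finite index subgroup of $\Gamma_v$. Such a subgroup is Zariski dense, so $g$ would be central. This proves the claim. By the normal subgroup theorem, $\Lambda$ contains a finite index subgroup of $\Gamma_v$.

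We finish with an argument of Venkataramana; see also \cite[Lemma 2.8]{LZ}. By strong approximation \cite{Pra77}, the closure $O$ of the projection of $\Lambda$ to $G'$ is open. A proper open subgroup of $G_w$ is compact \cite{Pra82}. So for each $w\neq v$, either $O$ contains $G_w$, or $O\cap G_w$ is compact and open. In the second case the projection of $O$ to $G_w$ is compact, since it normalizes $O\cap G_w$. Hence $O$ is the product of $\prod_{w\in S''}G_w$ and a compact open subgroup of the remaining factors, for some $S''\subseteq S\setminus\{v\}$.

The group $\Gamma_O:=\Gamma\cap(G_v\times O)$ is $(S''\cup\{v\})$-arithmetic and contains $\Lambda$. Since $\Lambda$ is dense in $O$, we have $\Gamma_O=\Lambda\cdot(\Gamma_v\cap\Gamma_O)$. As $\Lambda$ contains a finite index subgroup of $\Gamma_v$, it has finite index in $\Gamma_O$.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{intro:graph}]
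Every infinite commensurated subgroup $\Lambda$ of $\Gamma$ has finite index. In the archimedean case this is Theorem \ref{intro:outer}. In the non-archimedean case, Lemma \ref{lem:inforder} and Theorem \ref{intro:nonarch} show that $\Gamma$ is elliptic on the Schlichting completion. So $\Lambda$ is commensurable with a normal subgroup, and (F1) applies.

Given a homomorphism from $\Gamma$ to a \tdlc group, the preimage of a compact open subgroup is commensurated. If it is finite, the kernel is finite and the image is discrete. If it has finite index, the image is relatively compact. The statement about graphs follows, because the automorphism group of a connected locally finite graph is a \tdlc group whose vertex stabilizers are compact and open.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:GS}]
By Theorem \ref{intro:outer}, $\Gamma$ normalizes a subgroup $\Lambda'\leq G$ commensurable with $\Lambda$. This subgroup is again discrete and Zariski dense. The identity component of its normalizer centralizes it, and is therefore trivial. So the normalizer is a discrete group containing the lattice $\Gamma$, necessarily with finite index. Thus $\Lambda'\cap\Gamma$ has finite index in $\Lambda'$. It is an infinite normal subgroup of $\Gamma$, so it has finite index in $\Gamma$ as well.
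\end{proof}

\end{document}
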